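\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bH}{{\mathbb H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\uO}{\underline{\Omega}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\relint}{\operatorname{relint}}
\newcommand{\RZ}{\operatorname{RZ}}
\newcommand{\Spec}{\operatorname{Spec}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
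\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title{Du Bois complexes in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over an algebraically closed field of any characteristic, we compute the Deligne - Du Bois complex of the varieties
which are locally spectra of toric face rings. We also prove that multiplicity-free subvarieties of flag varieties
have Du Bois and rational singularities. Resolution of singularities is not assumed.
\end{abstract}

\maketitle

\section*{Introduction}

The Deligne - Du Bois complex~\cite{DB81} is the substitute for the de Rham complex on a singular complex variety.
Its classical construction needs resolution of singularities, but there is a description which makes sense over every field.
If $a$ is the projection from the cdh site of $X$ to its Zariski site, set
$$
\uO^j_X=Ra_*\Omega^j_{cdh},\qquad \tilde\Omega^j_X=h^0(\uO^j_X),
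$$
where $\Omega^j_{cdh}$ is the sheafification of K\"ahler $j$-forms. In characteristic zero, these are the graded pieces
of the complex of Du Bois, and the $h$-differentials~\cite{HJ14}. In any characteristic, we say that $X$ is
{\em Du Bois} if $\cO_X\to\uO^0_X$ is a quasi-isomorphism.

We study two classes of singularities of combinatorial origin. Both exist in every characteristic, and both are well understood
in characteristic zero:
\begin{itemize}
\item {\em Spectra of toric face rings.} They include normal and non-normal affine toric varieties, Stanley-Reisner schemes,
normal crossings and the pinch point. Building on Danilov~\cite{Dan78} and Ishida~\cite{Ish85}, Ambro~\cite{Am17}
proved in characteristic zero that $\uO^j_X$ is a sheaf, given by a combinatorial formula. For normal toric varieties, see also~\cite{CHWW09}.
\item {\em Multiplicity-free subvarieties of flag varieties}, that is irreducible subvarieties whose class is a sum of distinct Schubert classes.
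They include Schubert varieties, closures of linear spaces in $(\bP^1)^n$, and irreducible hypersurfaces of degree at most one
in each variable. Brion~\cite{Br03} proved that they are normal and Cohen-Macaulay, and that in characteristic zero they have rational singularities.
\end{itemize}

In characteristic $p$, the proofs break down. Already for smooth $X$, the equality $\uO^j_X=\Omega^j_X$ is obtained
in~\cite[Theorem 4.7]{Gei06} by assuming strong resolution of singularities, and in~\cite{HKK17,HK18} only for $h^0$.
Larson~\cite{Lar26} showed that multiplicity-free varieties are $F$-rational, though not always $F$-pure. This does not settle
the vanishing of the higher direct images of $\cO$, since the Grauert-Riemenschneider theorem is not available.

We remove the restriction on the characteristic in both cases. Throughout, $k$ is an algebraically closed field.
The notation for toric face rings is recalled in Section 3.

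\begin{thm}\label{main}
Let $X/k$ be a variety such that the completed local ring at each closed point is isomorphic, over $k$, to a completed local ring
of a toric face ring.
\begin{itemize}
\item[a)] $\uO^j_X=\tilde\Omega^j_X$ for every $j$, and this sheaf is coherent. If $X=\Spec k[\cM]$, then
$$
\Gamma(X,\tilde\Omega^j_X)=\bigoplus_{\sigma\in\Delta}\ \bigoplus_{m\in\Lambda_\sigma\cap\relint\sigma}
\chi^m\cdot\wedge^j(k\otimes_\Z\Lambda_\sigma),\qquad \Lambda_\sigma=S_\sigma-S_\sigma .
$$
\item[b)] $X$ is Du Bois if and only if it is seminormal.
\item[c)] Suppose $X=\Proj k[\cM]$, for a grading $M\to\Z$ which is positive on $|\cM|\setminus 0$. Then the spectral sequence
$$
E_1^{ji}=H^i(X,\tilde\Omega^j_X)\Longrightarrow \bH^{i+j}(X,\tilde\Omega^*_X)
$$
degenerates at $E_1$, and $H^i(X,\tilde\Omega^j_X\otimes L)=0$ for $i>0$ and $L$ ample.
\end{itemize}
\end{thm}

The condition in b) is seminormality, which in characteristic $p$ is weaker than weak normality.

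\begin{thm}\label{mf}
Let $X$ be a multiplicity-free subvariety of a flag variety over $k$.
\begin{itemize}
\item[a)] $X$ is Du Bois.
\item[b)] $\varinjlim_Y R^i\pi_*\cO_Y=0$ for $i>0$, where $\pi\colon Y\to X$ runs over the proper birational morphisms with $Y$ integral.
\item[c)] If such a $Y$ is smooth, then $R\pi_*\cO_Y=\cO_X$ and $R\pi_*\omega_Y=\omega_X$.
\end{itemize}
\end{thm}

These results fall short of a general Du Bois theory in characteristic $p$. We do not prove that $\uO^j_X$ has coherent cohomology
for every $X$. Nor do we decide whether all $F$-pure singularities are Du Bois (see~\cite{Kaw26} for vanishing theorems on $F$-pure threefolds).

The paper is organized as follows. Section 1 collects what we need on the cdh topology and on valuation rings.
In Section 2 we compute the cdh cohomology of differential forms on the projective line over a valuation ring, and deduce the
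smooth case. The idea of reaching smooth varieties through a $\bP^1$-bundle formula, checked on valuation rings, is taken from
the work of Elmanto and Morrow on motivic and syntomic cohomology~\cite{EM23}. Our computation combines Milnor's induction on the degree
of a pole~\cite{Mil70} with Mac Lane's construction of valuations from key polynomials~\cite{ML36}.
Section 3 proves Theorem~\ref{main}, by the induction on orbits used by Danilov and Ambro. Section 4 proves Theorem~\ref{mf},
by Brion's induction on minimal parabolic subgroups.

\section{Preliminary}

\subsection{cdh cohomology}

All schemes are quasi-compact and separated over $k$, and all differentials are relative to $k$.
For $S$ of finite type, set $\bH^j(S)=R\Gamma_{cdh}(S,\Omega^j_{cdh})$. Thus $j$ is the degree of the forms, and $\bH^j(S)$ is a complex.
An arbitrary $S$ is a limit of schemes of finite type $S_\lambda$ with affine transition maps, and we set
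$\bH^j(S)=\varinjlim\bH^j(S_\lambda)$. For $Z\subseteq S$ closed, $\bH^j(S,Z)$ is the homotopy fiber of $\bH^j(S)\to\bH^j(Z)$.
We use the following facts.

\begin{itemize}
\item[(A)] $\bH^j$ satisfies Nisnevich descent, and $\bH^j(S)=\bH^j(S_{red})$. If $f\colon S'\to S$ is proper and an isomorphism over $S\setminus Z$,
with $f$ and $Z\subseteq S$ of finite presentation, then $\bH^j(S,Z)=\bH^j(S',f^{-1}Z)$.
\item[(B)] Henselian valuation rings form a conservative family of points for the cdh topology~\cite{GK15}. So $\bH^j(V)=\Omega^j_V$ for such a ring $V$.
Also, a map of bounded below complexes of presheaves with cdh descent is a quasi-isomorphism if it is one on these rings.
\item[(C)] If $V$ is a valuation ring over $k$, then $\Omega^1_V$ is torsion free~\cite[Corollary 6.5.21]{GR03}. It is therefore flat, and so are all $\Omega^j_V$.
\item[(D)] For $X$ of finite type, $\Gamma(X,\tilde\Omega^j_X)=\varprojlim\Omega^j_V$, the limit over the category of morphisms
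$\Spec V\to X$ from valuation rings~\cite{HK18}.
\end{itemize}

Suppose all local rings of $S$ are valuation rings. Then so are their henselizations, and (A), (B) give
$\bH^j(S)=R\Gamma_{Nis}(S,\Omega^j)=R\Gamma(S,\Omega^j_S)$.

\begin{lem}\label{et}
The cohomology sheaves of $\uO^j_X$ are quasi-coherent, and the formation of $\uO^j_X$ commutes with \'etale base change.
\end{lem}

\begin{proof}
Let $A\to B$ be an \'etale map of $k$-algebras of finite type. Consider $B\otimes_A\bH^j(S)\to\bH^j(S\otimes_AB)$, for $A$-schemes $S$.
Both sides have cdh descent. If $S=\Spec V$ is a henselian valuation ring, the local rings of $V\otimes_AB$ are valuation rings, so both
sides equal $\Omega^j_{V\otimes_AB}$. Apply (B).
\end{proof}

\subsection{Riemann-Zariski spaces}

Let $X$ be an integral variety. Let $\RZ(X)=\varprojlim Y$, where $Y\to X$ runs over the proper birational morphisms with $Y$ integral.
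Its points are the valuation rings of $k(X)$ with a center on $X$, and these are also its local rings.
Cohomology commutes with such limits of spectral spaces. So the derived direct image on $X$ of the structure sheaf is
$$
\cA_X=\varinjlim_Y R\pi_*\cO_Y .
$$
Its cohomology is quasi-coherent. If $f\colon X'\to X$ is proper and birational, then $Rf_*\cA_{X'}=\cA_X$.
If $U\to X$ is \'etale and $U$ is integral, the local rings of $\varprojlim (Y\times_XU)$ are valuation rings, so this limit is $\RZ(U)$.
Hence $\cA_U$ is the pullback of $\cA_X$.

\subsection{Logarithmic forms on a valuation ring}

Let $W$ be a valuation ring over $k$, with fraction field $E$. Let $0\ne t\in W$ and $I=\sqrt{tW}$. Define
$$
J^j(W,t)=\Ker(\Omega^j_W\to\Omega^j_{W/I})=I\,\Omega^j_W+dI\wedge\Omega^{j-1}_W .
$$
By (C), this is a submodule of $\Omega^j_E$. For a subgroup $U\subseteq E^\times$, let $I\dlog^jU$ be the
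$W$-module generated by the forms $a\dlog b_1\wedge\cdots\wedge\dlog b_j$, with $a\in I$ and $b_i\in U$.

\begin{lem}\label{log}
$I\dlog^j(W[1/t]^\times)\subseteq J^j(W,t)\subseteq I\dlog^j(E^\times)$.
\end{lem}

\begin{proof}
Since $W$ is local, $\Omega^1_W$ is generated by the logarithmic differentials of units. Together with $da=a\dlog a$, this gives the second inclusion.

The first inclusion is clear if $t$ is a unit, so assume it is not. Then $I$ is a prime ideal, and $cI=I$ for every $c\in W\setminus I$.
The quotient of $W[1/t]^\times$ by the subgroup generated by $W\setminus I$ is an archimedean ordered group.
We obtain a homomorphism $v\colon W[1/t]^\times\to\R$, such that $v(c)>0$ if and only if $c\in I$, and $v(c)=0$ if and only if $c$ or $c^{-1}$ lies in $W\setminus I$.
Consider $\omega=a\dlog b_1\wedge\cdots\wedge\dlog b_j$. If $a$ is divisible by all powers of $t$, then $\omega\in I\Omega^j_W$.
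Otherwise $v(a)$ is defined, and positive.

Suppose the image of $v$ is dense. Choose $\pi$ with $0<(j+1)v(\pi)<v(a)$. Each $b_i$ has the form $\pi^nc^{\pm1}$, with $c\in W$ and $v(c)<v(\pi)$.
So $\omega$ is an integral combination of forms
$$
\frac{a}{c_1\cdots c_j}\,dc_1\wedge\cdots\wedge dc_j\qquad (c_i\in W,\ v(c_i)\le v(\pi)),
$$
and these belong to $I\Omega^j_W$.

Suppose the image of $v$ is $\Z$, and let $v(\pi)=1$. Each $b_i$ has the form $\pi^nc^{\pm1}$, with $c\in W\setminus I$.
Since $cI=I$, it suffices to show $a\dlog\pi\in J^1(W,t)$ whenever $v(a)\ge1$. If $v(a)>1$, then $a/\pi\in I$.
If $v(a)=1$, then $\pi=ac^{\pm1}$ with $c\in W\setminus I$, and $a\dlog\pi=da\pm(a/c)dc$.
\end{proof}

\subsection{Complexes on a $\bP^1$-bundle}

Our $\bP^1$-bundles are locally trivial in the Zariski topology. The {\em support} of a complex is the set of points where its stalk is not acyclic.

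\begin{lem}\label{sat}
Let $f$ be a $\bP^1$-bundle, and $C$ a complex with quasi-coherent cohomology on the total space. If $Rf_*C=0$, the support of $C$ is a union of fibers of $f$.
\end{lem}

\begin{proof}
We may suppose the bundle is trivial. The Koszul resolution of the diagonal of $\bP^1$ gives an exact triangle
$$
f^*Rf_*C\to C\to f^*C'\otimes\cO(-1),\qquad C'=Rf_*(C(-1))[1].
$$
So $C\simeq f^*C'\otimes\cO(-1)$, and the claim follows since $f$ is faithfully flat.
\end{proof}

\section{The projective line over a valuation ring}

Let $V$ be a valuation ring over $k$, with fraction field $K$. A {\em model} is a proper flat $V$-scheme $Y$, with a morphism
$Y\to\bP^1_V$ which is an isomorphism over $K$. Being flat and of finite type over a valuation ring, it is of finite presentation.
The limit of all models is the space $P$ of valuation rings of $K(x)$ which contain $V$. We denote its structure sheaf by $\cO$.

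Projective models are cofinal. On such a model, a high power of an ample line bundle has two sections with no common zero on the closed fiber.
So the model is covered by two affine open subsets, and its quasi-coherent sheaves have no cohomology in degree $i\ge 2$.

Fix $0\ne t\in V$, and set $\cI=\sqrt{t\cO}$. This sheaf is the colimit of the inverse images of the quasi-coherent ideals $\sqrt{t\cO_Y}$.

\subsection{Functions}

\begin{lem}\label{fun}
$H^0(P,\cI)=\sqrt{tV}$, and $H^i(P,\cI)=0$ for $i>0$.
\end{lem}

\begin{proof}
Let $\cO_K=\cO\otimes_VK$. We have $R\Gamma(P,\cO_K)=R\Gamma(\bP^1_K,\cO)=K$. This computes $H^0(P,\cI)$, and the groups with $i\ge2$ vanish by the above.
The vanishing of $H^1$ means that every global section of $\cO_K/\cI$ is the class of a constant.

Suppose first $K$ is algebraically closed. Then every model is dominated by a model $Y$ with nodal fibers~\cite{Tem10}.
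These fibers are reduced and connected, of arithmetic genus zero. Therefore $H^1(Y,\cO_Y)=0$ and
$\sqrt{t\cO_Y}=\sqrt{tV}\otimes_V\cO_Y$. Since $\sqrt{tV}$ is flat, $H^1(Y,\sqrt{t\cO_Y})=0$, and we pass to the limit.

In general, extend $V$ to a valuation ring $\bar V$ of $\bar K$. The induced map $\bar P\to P$ is surjective, since the extensions of a
valuation to $\bar K$ are conjugate. The pullback is injective on the stalks of $\cO_K/\cI$, because
$\sqrt{t\bar W}\cap K(x)=\sqrt{tW}$ whenever $\bar W$ extends $W$.
Let $s$ be a global section of $\cO_K/\cI$. Evaluation at the rational point $\infty$ gives $s(\infty)\in K/\sqrt{tV}$.
After subtracting a constant, $s(\infty)=0$. The pullback of $s$ to $\bar P$ is constant and vanishes at $\infty$, so it is zero. Therefore $s=0$.
\end{proof}

\begin{cor}\label{gg}
Let $\cF$ be an $\cO$-submodule of a constant sheaf of $K(x)$-vector spaces. If $\cF$ is generated by global sections, then $H^1(P,\cI\cF)=0$.
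\end{cor}

\begin{proof}
Cohomology commutes with filtered unions, so we may suppose there is an exact sequence $0\to\cE\to\cO^n\to\cF\to0$.
The local rings of $P$ are valuation rings, so near each point some of the generators form a basis of $\cF$.
Then $\cE$ is locally free of finite rank, hence comes from a model. It follows that $H^2(P,\cI\otimes\cE)=0$.
Therefore $H^1(P,\cI\cF)$ is a quotient of $H^1(P,\cI)^n=0$.
\end{proof}

\subsection{Differential forms}

In this subsection, $V$ is henselian and $K=V[1/t]$. Let $\cJ^j$ be the subsheaf of the constant sheaf $\Omega^j_{K(x)}$ whose stalk
at $W\in P$ is $J^j(W,t)$. Let $\cL^j=\cI\dlog^j(K(x)^\times)$. By Corollary~\ref{gg},
\begin{equation}\label{L}
H^1(P,\cL^j)=0 .
\end{equation}

Let $Q\in\bP^1_K$ be a closed point, with local ring $\cO_Q$. The integral closure $V_Q$ of $V$ in $K(Q)$ is a valuation ring, since $V$ is henselian.
The points $W\in P$ with $W[1/t]=\cO_Q$ are the preimages in $\cO_Q$ of the localizations of $V_Q$.
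They form a closed subset $i_Q\colon\Spec V_Q\to P$. A point $W$ which lies in none of these subsets satisfies $W[1/t]=K(x)$.
Denote by $J^j_Q$ the module $J^j(V_Q,t)$, and also the associated sheaf on $\Spec V_Q$.

\begin{lem}\label{res}
For $j\ge1$, the residues induce an exact sequence
$$
0\to\cJ^j\to\cL^j\to\bigoplus_Q{i_Q}_*J^{j-1}_Q\to0 .
$$
\end{lem}

\begin{proof}
The forms of $\cL^j$ have logarithmic poles. Their residues are well defined even if $K(Q)/K$ is inseparable, because we use differentials relative to the perfect field $k$.
We check exactness at $W\in P$, with $I=\sqrt{tW}$. If $W[1/t]=K(x)$, it is Lemma~\ref{log}.

Suppose $W$ is the preimage in $\cO_Q$ of a localization $V'$ of $V_Q$. Let $\pi$ be a uniformizer of $\cO_Q$.
Since $K(x)^\times=\pi^\Z\cdot\cO_Q^\times$, Lemma~\ref{log} gives
$$
\cL^j_W=\cJ^j_W+\dlog\pi\wedge I\dlog^{j-1}(\cO_Q^\times).
$$
The forms in $\cJ^j_W$ are regular at $Q$, and the residue of $\dlog\pi\wedge\beta$ is $\beta|_Q$.
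By Lemma~\ref{log} for $V'$, the image of the residue map is $J^{j-1}(V',t)$.
If $\beta|_Q=0$, then $\dlog\pi\wedge\beta$ belongs to $d\pi\wedge\Omega^{j-1}_W[1/t]$. This module is contained in $\cJ^j_W$, since $\pi/t^n\in I$ for all $n$, and
$$
t^{-n}d\pi=d(\pi/t^n)+n(\pi/t^{n+1})\,dt .\qedhere
$$
\end{proof}

The next lemma is the main point.

\begin{lem}\label{key}
Let $Q\ne\infty$ be a closed point of degree $n$, and $a\in\sqrt{tV_Q}$. There exists $\theta\in H^0(P,\cL^1)$ with residue $a$ at $Q$,
whose other poles are at $\infty$ or at points of degree less than $n$.
\end{lem}

\begin{proof}
Let $q\in K[x]$ be the monic irreducible polynomial of $Q$. Let $\cF$ be the $\cO$-module generated by the forms $\dlog f$,
where $f$ is a non-zero polynomial of degree less than $n$. Let $\cF'=\cF+\cO\dlog q$.
We may suppose $a\ne0$. Let $g$ be the polynomial of degree less than $n$ which represents $a$. We claim that $P$ is the union of the open subsets
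$$
U_1=\{W;\ \dlog q\in\cF_W\},\qquad U_2=\{W;\ g\in\cI_W\}.
$$

Let $W\notin U_1$, with valuation $w$. Let $f_1,f_2$ be non-zero polynomials of degree less than $n$. Write $f_1f_2=hq+r$, with $h,r$ of degree less than $n$.
Note that $r\neq 0$. Suppose $h\ne0$ and $w(hq)\le w(f_1f_2)$. Then $w(hq)\le w(r)$ as well, and
$$
\dlog q=\frac{f_1f_2}{hq}\dlog(f_1f_2)-\frac{r}{hq}\dlog r-\dlog h\in\cF_W,
$$
a contradiction. Therefore $w(r)=w(f_1)+w(f_2)$. This shows that
$$
(f\bmod q)\mapsto w(f)\qquad(\deg f<n)
$$
is a valuation of the field $K(Q)$. Its ring contains $V$, hence also $V_Q$. Since $a^N\in tV_Q$ for some $N$, we obtain $Nw(g)\ge w(t)$.
So $W\in U_2$, and the claim holds.

The sheaf $\cI\cF'/\cI\cF$ is zero on $U_1$. So the class of $g\dlog q$ on $U_2$ extends to a global section of this sheaf.
By Corollary~\ref{gg}, it lifts to $\theta\in H^0(P,\cI\cF')$. The forms of $\cF$ have poles only at $\infty$ and at points of degree less than $n$.
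In particular $\cO_Q\notin U_1$, and $\theta-g\dlog q$ is regular at $Q$. So $\theta$ has the required properties.
\end{proof}

\begin{prop}\label{rel}
We have $H^0(P,\cJ^j)=J^j(V,t)$ and $H^i(P,\cJ^j)=0$ for $i\ge2$. The product with $c_1(\cO(1))$ is an isomorphism $J^{j-1}(V,t)\to H^1(P,\cJ^j)$.
\end{prop}

\begin{proof}
For $j=0$ this is Lemma~\ref{fun}, so let $j\ge1$. The sheaf $\cJ^j$ is the colimit of the inverse images of the quasi-coherent sheaves
$\Ker(\Omega^j_Y\to\Omega^j_{(Y\otimes V/t)_{red}})$. Therefore $H^i=0$ for $i\ge2$, and
$$
H^i(P,\cJ^j)\otimes_VK=H^i(\bP^1_K,\Omega^j).
$$
A global section of $\cJ^j$ thus belongs to $H^0(\bP^1_K,\Omega^j)=\Omega^j_K$. Restricting it to $\infty$, we see that it belongs to $J^j(V,t)$.

By Lemma~\ref{res} and~\eqref{L}, $H^1(P,\cJ^j)$ is the cokernel of the residue map
$$
H^0(P,\cL^j)\to\oplus_QJ^{j-1}_Q .
$$
Let $Q\ne\infty$ have degree $n$. By Lemma~\ref{log}, the group $J^{j-1}_Q$ is generated by the forms $a\dlog b_1\wedge\cdots\wedge\dlog b_{j-1}$,
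with $a\in\sqrt{tV_Q}$ and $b_i\in K(Q)^\times$. Represent $b_i$ by a polynomial $f_i$ of degree less than $n$, and let $\theta$ be given by Lemma~\ref{key}. Then
$$
\theta\wedge\dlog f_1\wedge\cdots\wedge\dlog f_{j-1}\in H^0(P,\cL^j)
$$
has the given generator as residue at $Q$. Its other residues are at $\infty$ or at points of smaller degree.
By induction on $n$, the summand $J^{j-1}_\infty=J^{j-1}(V,t)$ maps onto $H^1(P,\cJ^j)$.

After tensoring with $K$, this surjection becomes the isomorphism $\Omega^{j-1}_K\to H^1(\bP^1_K,\Omega^j)$ given by $\pm c_1(\cO(1))$.
Its source is torsion free, so it is bijective. In particular $H^1(P,\cJ^j)$ is torsion free, and the map is the product with $\pm c_1(\cO(1))$ already over $V$.
\end{proof}

\subsection{Projective bundles and smooth varieties}

\begin{thm}\label{pb}
Let $f\colon X'\to X$ be a $\bP^1$-bundle over a variety. Then $Rf_*\uO^0_{X'}=\uO^0_X$, and $Rf_*\cA_{X'}=\cA_X$ if $X$ is integral.
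If $X'=\bP^1\times X$, then
$$
(f^*,\ c_1(\cO(1))\cdot f^*)\colon\uO^j_X\oplus\uO^{j-1}_X[-1]\to Rf_*\uO^j_{X'}
$$
is a quasi-isomorphism for every $j$.
\end{thm}

\begin{proof}
We may suppose the bundle is trivial. Consider the derived direct image of $\cO$ under $\RZ(X')\to\RZ(X)$. Its stalk at $V$ is $R\Gamma(P,\cO)$,
which equals $V$ by Lemma~\ref{fun} with $t=1$. This proves the statement on $\cA$.

By (B), it remains to show that $\bH^j(V)\oplus\bH^{j-1}(V)[-1]\to\bH^j(\bP^1_V)$ is a quasi-isomorphism for every henselian valuation ring $V$.
Intersect $V$ with the subfields of $K$ which are relatively algebraically closed, of finite transcendence degree over $k$.
This writes $V$ as a filtered union of henselian valuation rings of finite rank. So we may use induction on the rank.
If $V$ is a field, the local rings of $\bP^1_V$ are valuation rings, and the claim is the usual formula in Zariski cohomology.

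Otherwise, choose $t$ such that $\sqrt{tV}$ is the prime ideal of height one. Then $K=V[1/t]$, and the claim holds for $V/\sqrt{tV}$ by induction.
By (A), $\bH^j(\bP^1_V,\bP^1_{V/t})=\bH^j(Y,Y\otimes V/t)$ for every model $Y$. The right hand side is the Zariski hypercohomology of a complex on $Y$ with stalks
$\bH^j(\cO_{Y,y},\cO_{Y,y}/t)$. In the limit we obtain a complex on $P$, with stalks $\bH^j(W,W/t)=J^j(W,t)$. Therefore
$$
\bH^j(\bP^1_V,\bP^1_{V/t})=R\Gamma(P,\cJ^j).
$$
By Proposition~\ref{rel}, the claim holds for the pair $(V,V/t)$. Hence it holds for $V$.
\end{proof}

\begin{cor}\label{sm}
If $X$ is smooth and connected, then $\uO^j_X=\Omega^j_X$ and $\cA_X=\cO_X$.
\end{cor}

\begin{proof}
By \'etale base change, we may suppose $X=(\bP^1)^n$. Let $C$ be the cone of $\Omega^j_X\to\uO^j_X$, or of $\cO_X\to\cA_X$.
By Theorem~\ref{pb} and induction on $n$, we have $Rf_*C=0$ for each of the $n$ projections $f\colon X\to(\bP^1)^{n-1}$.
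By Lemma~\ref{sat}, the support of $C$ is a union of fibers for each projection. If it is not empty, it contains the generic point of $X$. But $C$ is acyclic there.
\end{proof}

The statement on $\cA_X$ should be compared with the theorem of Chatzistamatiou and R\"ulling~\cite{CR11}, that $R\pi_*\cO_Y=\cO_X$ if both $X$ and $Y$ are smooth.

\section{Toric face rings}

We follow the notation of~\cite{Am17}. Let $\cM=(M,\Delta,(S_\sigma)_{\sigma\in\Delta})$ be a monoidal complex. Thus $\Delta$ is a finite rational fan in the lattice $M$,
whose cones need not be pointed, $S_\sigma\subseteq M$ is a finitely generated semigroup spanning $\sigma$, and $S_\sigma\cap\tau=S_\tau$ for $\tau\prec\sigma$.
The ring $k[\cM]$ has basis $\chi^m$, for $m\in|\cM|=\cup_\sigma S_\sigma$. The product $\chi^m\chi^{m'}$ equals $\chi^{m+m'}$ if $m,m'$ lie in a common cone, and is zero if they do not.

Let $X=\Spec k[\cM]$ and $\Lambda_\sigma=S_\sigma-S_\sigma$. The torus orbits of $X$ are $O_\sigma=\Spec k[\Lambda_\sigma]$. Define
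$$
A^j(X)=\bigoplus_{\sigma\in\Delta}A^j_\sigma,\qquad
A^j_\sigma=\bigoplus_{m\in\Lambda_\sigma\cap\relint\sigma}\chi^m\cdot\wedge^j(k\otimes\Lambda_\sigma).
$$
This is a $k[\cM]$-module, by means of the maps $k\otimes\Lambda_\tau\to k\otimes\Lambda_\sigma$ for $\tau\prec\sigma$. In characteristic $p$, these maps may have a kernel.
The ring $A^0(X)$ is again a toric face ring, and it is the seminormalization of $k[\cM]$ (a result of Nguyen, see~\cite[Section 2.2]{Am17}).

\begin{thm}\label{tor}
There is a natural quasi-isomorphism $A^j(X)\to\bH^j(X)$. The exterior differential corresponds to $\chi^m\cdot\omega\mapsto\chi^m\cdot(m\wedge\omega)$.
\end{thm}

\begin{proof}
The seminormalization of $X$ is finite, and it is an isomorphism on each orbit. By (A) and induction on the number of orbits, it does not change $\bH^j$.
So we may suppose $X$ is seminormal.

We first construct a map $A^j(X)\to\Gamma(X,\tilde\Omega^j_X)$. Let $m\in\Lambda_\tau\cap\relint\tau$ and $u_1,\ldots,u_j\in\Lambda_\tau$.
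For $s\in S_\tau$, we have $Nm-s\in S_\tau$ for $N\gg0$. So the characters $\chi^{u_i}$ are units on the open set $\chi^m\ne0$.
Let $\Spec V\to X$ be a morphism from a valuation ring, and let $t\in V$ be the image of $\chi^m$. If $t=0$, set $\omega_V=0$. Otherwise, set
$$
\omega_V=t\dlog\chi^{u_1}\wedge\cdots\wedge\dlog\chi^{u_j}.
$$
By Lemma~\ref{log}, $\omega_V\in J^j(V,t)\subseteq\Omega^j_V$. Let $V\to V'$ be a map of valuation rings over $X$.
If $t$ maps to zero, then $V\to V'$ factors through $V/\sqrt{tV}$, so $\omega_V$ maps to $0=\omega_{V'}$.
If not, the image of $\omega_V$ agrees with $\omega_{V'}$ after inverting $t$, hence they are equal by (C).
By (D), the family $(\omega_V)$ is a section of $\tilde\Omega^j_X$. We take it as the image of $\chi^m\cdot u_1\wedge\cdots\wedge u_j$.

By (C) and (D), a section of $\tilde\Omega^j_X$ is determined by its values on fields. So our map is $k[\cM]$-linear, compatible with $d$, and compatible with restriction to subfans.

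We show that $A^j(X)\to\bH^j(X)$ is a quasi-isomorphism, by induction on the number of cones. Let $\sigma$ be a maximal cone, and let
$X'=X\setminus O_\sigma$ be the closed subvariety defined by $\Delta\setminus\{\sigma\}$, possibly empty. It suffices to show that
$$
A^j_\sigma\to\bH^j(X,X')
$$
is a quasi-isomorphism. Let $Y\to\bar X_\sigma=\Spec k[\Lambda_\sigma\cap\sigma]$ be a toric resolution, with toric boundary $D=\sum D_a$.
The morphism $Y\to X$ is proper, and an isomorphism over $O_\sigma$. By (A), $\bH^j(X,X')=\bH^j(Y,D)$.

All intersections of components of $D$ are smooth. By (A) and Corollary~\ref{sm}, $\bH^j(Y,D)$ is the hypercohomology of
$$
\Omega^j_Y\to\oplus_a\Omega^j_{D_a}\to\oplus_{a<b}\Omega^j_{D_a\cap D_b}\to\cdots
$$
In every characteristic, one checks on monomial forms that this complex is a resolution of
$$
\Omega^j_Y(\log D)(-D)=\cO_Y(-D)\otimes\wedge^j(k\otimes\Lambda_\sigma).
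$$
Now $\cO_Y(-D)\simeq\omega_Y$. The variety $\bar X_\sigma$ is Cohen-Macaulay and $H^i(Y,\cO_Y)=0$ for $i>0$, over any field~\cite{Dan78}.
By duality, $H^i(Y,\cO_Y(-D))=0$ for $i>0$. The global sections of $\cO_Y(-D)$ have basis $\chi^m$, for $m\in\Lambda_\sigma\cap\relint\sigma$.
Therefore $\bH^j(X,X')$ is isomorphic to $A^j_\sigma$, placed in degree zero. This isomorphism is the map constructed above, as the two agree on $O_\sigma$.
\end{proof}

\begin{exmp}
The pinch point is $\Spec k[S]$, where $S$ is generated by $(2,0)$, $(0,1)$, $(1,1)$. In characteristic $2$ it is seminormal, but not weakly normal.
By Theorem~\ref{tor}, it is Du Bois. For the ray $\tau$ through $(1,0)$, the map $k\otimes\Lambda_\tau\to k\otimes\Z^2$ is zero.
So $d\chi^{(2,0)}$ is a non-zero torsion section of $\tilde\Omega^1$. This is the torsion phenomenon found in~\cite{HKK17}.
\end{exmp}

\begin{proof}[Proof of Theorem~\ref{main}]
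By Artin approximation~\cite{Ar69}, each closed point of $X$ has an \'etale neighborhood in common with a point on the spectrum of a toric face ring.
Seminormalization commutes with \'etale base change. So a) and b) follow from Lemma~\ref{et} and Theorem~\ref{tor}.

For c), let $M_0\subset M$ be the sublattice of degree zero. The open sets $D_+(\chi^s)$ and their intersections are spectra of toric face rings with respect to $M_0$.
Remove the orbits one at a time, as in the proof of Theorem~\ref{tor}. We obtain an equivariant filtration of $\tilde\Omega^j_X$, with quotients
$$
\nu_*\omega_Z\otimes\wedge^j(k\otimes\Lambda_Z).
$$
Here $\nu\colon Z\to X$ is the normalization of an orbit closure, $\Lambda_Z$ is the character lattice of the orbit, and $\omega_Z$ is identified with the ideal of the toric boundary.
On the normal projective toric variety $Z$, we have $H^i(Z,\omega_Z\otimes\nu^*L)=0$ for $i>0$~\cite{Dan78}. This gives the vanishing.

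The cohomology of $\omega_Z$ is dual to that of $\cO_Z$, so it has weight $0\in M_0$. Therefore $H^i(X,\tilde\Omega^j_X)$ has weight zero for all $i,j$.
The \v Cech double complex of $\tilde\Omega^*_X$ is $M_0$-graded, and by Theorem~\ref{tor} the differential $d$ vanishes on its part of weight zero. So the spectral sequence degenerates at $E_1$.
\end{proof}

\section{Multiplicity-free varieties}

Let $G$ be a connected semisimple group over $k$, with Borel subgroup $B$. A {\em flag variety} is the quotient of $G$ by a reduced parabolic subgroup.
We use Brion's theorem that multiplicity-free subvarieties of flag varieties are normal and Cohen-Macaulay, in every characteristic~\cite{Br03}.

For a simple root $\alpha$, let $P_\alpha\supset B$ be the associated minimal parabolic subgroup. The projection $f_\alpha\colon G/B\to G/P_\alpha$ is a $\bP^1$-bundle.

We treat the two statements a) and b) of Theorem~\ref{mf} together. For an integral variety $X$, let $C_X$ be the cone of $\cO_X\to\uO^0_X$ in the first case,
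and the cone of $\cO_X\to\cA_X$ in the second. By Theorem~\ref{pb},
\begin{equation}\label{bun}
Rf_*C_{X'}=C_X\quad\text{for every $\bP^1$-bundle } f\colon X'\to X .
\end{equation}

\begin{lem}\label{step}
Let $X\subset G/B$ be multiplicity-free, let $f=f_\alpha$, $Z=f(X)$ and $X'=f^{-1}(Z)$. Suppose $X\ne X'$. Then $X'$ is multiplicity-free, and $Rf_*C_X=C_Z$.
\end{lem}

\begin{proof}
The morphism $X\to Z$ is generically finite, say of degree $d$, and $f^*f_*[X]=d[X']$. The operator $f^*f_*$ sends a Schubert class $[X_w]$ to $[X_{ws_\alpha}]$ if $ws_\alpha>w$,
and to zero otherwise. So $d[X']$ is a sum of distinct Schubert classes. Therefore $d=1$, and $X'$ is multiplicity-free (this argument is from~\cite{Br03}).
By Brion's theorem $X'$ is normal, hence so is $Z$.

It follows that $f_*\cO_X=\cO_Z$. Since the fibers of $f$ are curves, $R^1f_*\cO_X$ is a quotient of $R^1f_*\cO_{X'}=0$. Thus $Rf_*\cO_X=\cO_Z$.
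Since $X\to Z$ is proper and birational, $Rf_*\cA_X=\cA_Z$.

Let $T\subset Z$ be the closed set over which $X$ contains the whole fiber of $f$. Over $Z\setminus T$, the morphism $X\to Z$ is finite and birational, hence an isomorphism.
Over $T$, with the reduced structures, it is a $\bP^1$-bundle. By (A) and Theorem~\ref{pb}, $Rf_*\uO^0_X=\uO^0_Z$. In both cases, we obtain $Rf_*C_X=C_Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mf}]
Suppose first $X\subseteq G/B$. We show $C_X=0$, by descending induction on $\dim X$. If $X=G/B$, this is Corollary~\ref{sm}. Let $X\ne G/B$, and let
$\Sigma$ be the set of closed points in the support of $C_X$. We claim that for every simple root $\alpha$, the set $\Sigma$ is a union of fibers of $f_\alpha$ on closed points.
We use the notation of Lemma~\ref{step}.

If $X=X'$, then $X$ is a product with $\bP^1$, locally over $Z$. The claim holds since $\mathrm{PGL}_2(k)$ acts transitively on $\bP^1(k)$.
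If $X\ne X'$, then $C_{X'}=0$ by induction, so $C_Z=0$ by~\eqref{bun}. Lemma~\ref{step} gives $R{f_\alpha}_*C_X=0$, and the claim follows from Lemma~\ref{sat}.

The preimage of $\Sigma$ in $G$ is thus stable under right multiplication by every $P_\alpha$. These subgroups generate $G$, and $\Sigma\subseteq X\ne G/B$.
Therefore $\Sigma$ is empty. Since $C_X$ has quasi-coherent cohomology, $C_X=0$.

Now let $X$ lie in an arbitrary flag variety. Its preimage in $G/B$ is multiplicity-free, since distinct Schubert classes pull back to distinct Schubert classes.
The fibers of the projection are flag varieties, and it is locally trivial. So $X$ is covered by open sets $U$ such that $U\times\bA^r$ is an open subset of this preimage.
Then $C_{U\times\bA^r}=0$, hence $C_{U\times(\bP^1)^r}=0$, and $C_U=0$ by~\eqref{bun}. This proves a) and b).

Finally, let $\pi\colon Y\to X$ be proper and birational, with $Y$ smooth. By Corollary~\ref{sm},
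$$
R\pi_*\cO_Y=R\pi_*\cA_Y=\cA_X=\cO_X .
$$
Since $X$ is Cohen-Macaulay, Grothendieck duality gives $R\pi_*\omega_Y=\omega_X$.
\end{proof}

\end{document}
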